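\documentclass[reqno,11pt]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{introthm}{Theorem}
\renewcommand{\theintrothm}{\Alph{introthm}}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\bbA}{\mathbb{A}}
\newcommand{\kk}{\Bbbk}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cX}{\mathcal{X}}
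\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\rH}{\mathrm{H}}
\newcommand{\HBM}{\mathrm{H}_{\mathrm{BM}}}
\newcommand{\HH}{\mathsf{HH}}
\newcommand{\HHH}{\mathsf{HHH}}
\newcommand{\GL}{\mathsf{GL}}
\newcommand{\Mat}{\mathsf{Mat}}
\newcommand{\FT}{\mathsf{FT}}
\newcommand{\sA}{\mathsf{A}}
\newcommand{\sR}{\mathsf{R}}
\newcommand{\mon}{\mathsf{mon}}
\newcommand{\forg}{\mathsf{forg}}
\newcommand{\add}{\mathsf{add}}
\newcommand{\pr}{\mathsf{pr}}
\newcommand{\nil}{\mathrm{nil}}
\newcommand{\adq}[2]{[#1/_{\!\mathrm{ad}}\,#2]}
\newcommand{\sh}[1]{\langle #1\rangle}
\DeclareMathOperator{\tr}{\mathsf{tr}}
\DeclareMathOperator{\im}{\mathsf{im}}
\DeclareMathOperator{\gr}{\mathsf{gr}}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Pure}{\mathsf{Pure}}

\title[Categorifying the Knots-Quivers Correspondence]{Categorifying the Knots-Quivers Correspondence using Potentials}
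\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The knots-quivers correspondence expresses the coloured HOMFLY-PT polynomials of a link through the generating series of a symmetric quiver. Its direct lift to link homology is known to fail. We show that a lift exists for every link once the quiver is given a potential. To any braid we attach an explicit finite symmetric quiver with potential. Its critical Cohomological Hall Algebra, taken with one loop nilpotent and with a sign twist at the negative crossings, has as its associated weight-graded space the triply graded HOMFLY-PT homology of the closure, in all exterior colours at once. Along the way we realise each Hochschild degree of the coloured homology of an arbitrary link as the twisted Borel--Moore homology of a single moduli stack.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

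\section{Introduction}

An identity between generating series is often the trace left by an isomorphism between cohomology groups. The \emph{knots-quivers correspondence} of \cite{KRSS19} was proposed with this in mind. At the level of series, it states that the coloured HOMFLY-PT polynomials of a knot, summed over all colours, are a specialisation of the DT generating series
\begin{equation}\label{eq:DT}
  \sum_{\delta\in\N Q_0}\frac{(-q^{1/2})^{\chi_Q(\delta,\delta)}}{\prod_{i\in Q_0}(1-q)\cdots(1-q^{\delta_i})}\,x^\delta
\end{equation}
of a finite symmetric quiver $Q$. This was proved for rational and arborescent links in \cite{SW21a,SW21b}, and recently for all links in \cite{XG26}.

Each side has a categorification. The polynomials are Euler characteristics of \emph{coloured HOMFLY-PT homology} \cite{KR08,MSV11,WW17}, while \eqref{eq:DT} counts the graded dimensions of the \emph{Cohomological Hall Algebra} (CoHA) of $Q$ \cite{KS11}. In \cite{KRSS19} the CoHA is proposed as the algebra of BPS states of the knot, and the quiver is conjectured to compute the homology for knots with a certain growth property. On the quiver side there has been progress on categorification: the linking and unlinking moves of \cite{EKL20b} were lifted to CoHA modules by van Garderen \cite{vG24}, and to quadratic algebras in \cite{DFKR24}.

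A comparison with link homology, however, meets an obstruction. Poincar\'e series admit no cancellation, so if every vertex carries one unit of colour then the vertices must match the generators of the uncoloured homology. For the knots $9_{42}$ and $10_{132}$ this is impossible \cite[Theorem~1.4]{XG26}, as had been anticipated in \cite{EKL20a,EKL23}. The latter paper conjectures a replacement for \eqref{eq:DT} with new types of vertices. This leaves a basic question: is the coloured homology of a link a CoHA at all?

In this paper we show that it is, for every link, provided one passes to the critical CoHA of a quiver \emph{with potential}. The use of potentials in connection with linking and unlinking was suggested in \cite{vG24}.

\subsection{The correspondence}

Let $L$ be an oriented link, written as the closure of a braid $\beta$. A \emph{colouring} $r\in\N^{\pi_0(L)}$ assigns an exterior power to each component. The unreduced coloured HOMFLY-PT homology
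\[
  \HHH(\beta,r)=\bigoplus_{w,h,j}\HHH^w_{h,j}(\beta,r)
\]
has a quantum degree $w$, a Hochschild degree $h$ and a homological degree $j$. Up to an overall shift it depends only on the coloured link.

In \S\ref{sec:quiver} we attach to $\beta$ a quiver with potential $(Q_\beta,W_\beta)$, together with a loop $z$ and one cycle for each negative crossing. We write $\cH_\beta=\bigoplus_\delta\cH_{\beta,\delta}$ for the critical CoHA of the representations on which $z$ is nilpotent, with coefficients twisted by the square root of the determinant of these cycles. The twist is a change of orientation data, and it is absent for positive braids. We write $\cH_{\beta,\delta}^{d,w}$ for the weight $w$ subquotient in cohomological degree $d$.

\begin{introthm}[Theorem~\ref{thm:main}]\label{introthm:A}
For every braid $\beta$ the quiver $Q_\beta$ is finite, symmetric and independent of the colouring. There is an injective linear map $(r,h)\mapsto\delta(r,h)$ such that $\cH_{\beta,\delta}=0$ for $\delta$ outside its image, and
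\[
  \cH^{d,w}_{\beta,\delta(r,h)}\;\cong\;\HHH^{\,w+3h+\kappa(r)}_{h,\;w-d-\nu(r)}(\beta,r),
\]
where $\kappa$ is an explicit quadratic polynomial and $\nu$ is an explicit linear form. Hence, up to regrading,
\[
  \gr^W\cH_\beta\;\cong\;\bigoplus_{r}\HHH(\beta,r),
\]
and this isomorphism respects the action of the tautological classes of the strands.
\end{introthm}

All the gradings of link homology thus have a meaning on the quiver side. The colours and the $a$-degree form the dimension vector, the $q$-degree is the weight, and the $t$-degree measures the failure of purity. Taking Poincar\'e series shows that the coloured superpolynomials of any knot, in a suitable framing, are a specialisation of the refined DT series of one quiver with potential (Corollary~\ref{cor:series}). In contrast with \cite{KRSS19}, the vertices of $Q_\beta$ correspond to pieces of the diagram and not to generators of homology.

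\subsection{A moduli stack for link homology}

The potential $W_\beta$ is linear in a set of arrows. Dimensional reduction \cite{Dav17} therefore turns Theorem~\ref{introthm:A} into a statement about a finitely presented algebra $A_\beta$. Let $\cZ_\delta$ be the stack of $\delta$-dimensional $A_\beta$-modules on which $z$ is nilpotent, and let $\cL_\Delta$ be the rank one sign local system given by the twist.

\begin{introthm}[Theorem~\ref{thm:BM}]\label{introthm:B}
For every braid, every colouring $r$ and every Hochschild degree $h$, the weight-graded Borel--Moore homology of $\cZ_{\delta(r,h)}$ with coefficients in $\cL_\Delta$ is isomorphic to $\HHH_h(\beta,r)$, up to an explicit regrading.
\end{introthm}

The closest earlier results are the following. Webster and Williamson \cite{WW17} obtain $\HHH(\beta,r)$ as the second page of a spectral sequence, and their construction is our starting point. For positive braids, one extremal Hochschild degree was related to moduli of sheaves in \cite{STZ17} and, for special braids, to Richardson varieties in \cite{GL24}. Trinh \cite{Tri21} treats all Hochschild degrees of \emph{uncoloured positive} braids. He finds them as isotypic components of a Springer action on the homology of a variety over the unipotent locus. Most links are not closures of positive braids, and a Springer action requires full flags, whose length grows with the colour. Two further steps are needed to reach a finite quiver.

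The first concerns the crossings. A positive crossing imposes that a certain square matrix is invertible. A negative crossing is an extension by zero, which is not a moduli condition. In \S\ref{sec:cross} we show that it can be replaced by one: the matrix is written as a \emph{sum of two} invertible matrices $b+b'$, and the coefficients are twisted by $\sqrt{\det(b^{-1}b')}$.

The second concerns the closure. In \S\ref{sec:closure} we show that Hochschild degree $h$ is isolated by asking the monodromy around the braid to have the form
\begin{equation}\label{eq:closureintro}
  \left(\begin{array}{c|c}1+z&y\\\hline 0&I_{h\times h}\end{array}\right),\qquad z\text{ nilpotent}.
\end{equation}
This needs only two extra vertices, whatever the colour. The proof uses Trinh's method of testing such statements on the Grothendieck--Springer sheaf.

\subsection{Further questions}

Theorem~\ref{introthm:A} gives $\bigoplus_r\HHH(\beta,r)$ an associative product. We do not show that this product is a link invariant, and $Q_\beta$ itself depends on the braid word. One would like to realise the Markov moves by operations on quivers with potential that extend the linking and unlinking of \cite{EKL20b,vG24}.

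Our quivers are also far from minimal. It would be interesting to know for which links the potential can be eliminated, as the refined conjectures of \cite{KRSS19} predict in favourable cases. Finally, we do not know whether a different quiver could avoid the nilpotency condition or the sign twist.

\section{Preliminaries}

\subsection{Sheaves and weights}

All stacks are quotients of schemes of finite type by connected linear algebraic groups. Sheaves on them are equivariant constructible complexes with coefficients in $\kk=\overline{\mathbb Q}_\ell$, and all functors are derived. We use the standard theory of weights and the decomposition theorem \cite{BBD82,BL94}.

Over $\C$ we write $\rH^{d,w}=\gr^W_w\rH^d$ for the subquotients of Deligne's weight filtration. Over $\F_p$, with $p\nmid2\ell$, cohomology and $\Ext$ groups are taken after base change to $\overline\F_p$, and $\rH^{d,w}\subset\rH^d$ is the sum of the generalised Frobenius eigenspaces of weight $w$. Only weights will matter, so we ignore twists by one-dimensional Frobenius modules of weight $0$. We put $\sh1=[1](1/2)$, so that
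\begin{equation}\label{eq:shift}
  (V\sh a[b])^{d,w}=V^{d+a+b,\,w+a}.
\end{equation}

An invertible function $\Delta$ on a stack $\cZ$ defines the sign local system $\cL_\Delta$ of the double cover $\sqrt\Delta$. We grade Borel--Moore homology cohomologically: if $\omega_\cZ$ is the dualising complex, then
\[
  \HBM^d(\cZ,\cL_\Delta)\coloneqq\rH^d(\cZ,\omega_\cZ\otimes\cL_\Delta)=\rH_c^{-d}(\cZ,\cL_\Delta)^\vee .
\]
The following standard fact allows us to move between the two ground fields.

\begin{lem}\label{lem:compare}
Let $Z$ be an affine scheme of finite type over $\Z$, with an action of a product $G$ of general linear groups and an invariant unit $\Delta$. For almost all $p$, the bigraded $\rH^\bullet(BG)$-module $\HBM^{\bullet,\bullet}([Z/G],\cL_\Delta)$ is the same over $\C$ and over $\F_p$.
\end{lem}
\begin{proof}
Twisted homology is the anti-invariant part of the homology of the double cover, so we may drop the twist. By \cite{Del75} the weight filtration is Galois stable, and for almost all $p$ specialisation identifies the filtration on $\HBM(Z)$ with the filtration by Frobenius weights. The spectral sequence $\rH^\bullet(BG)\otimes\HBM(Z)\Rightarrow\HBM([Z/G])$ is compatible with specialisation and with both kinds of weights. Hence the same holds for $[Z/G]$, in all degrees at once.
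\end{proof}

\subsection{Potentials and CoHA}\label{ssec:coha}

For a finite quiver $Q$ and $\delta\in\N Q_0$, let $R_\delta(Q)$ be the vector space of representations of dimension $\delta$, and let $\GL_\delta=\prod_i\GL_{\delta_i}$. The moduli stack is $\cM_\delta(Q)=[R_\delta(Q)/\GL_\delta]$, and the Euler form satisfies
\[
  \chi_Q(\delta,\delta)=\dim\GL_\delta-\dim R_\delta(Q).
\]
A \emph{potential} $W$ is a finite linear combination of cycles. It defines a function $\tr W$ on $\cM_\delta(Q)$, and we assume that $0$ is the only critical value. The complex of vanishing cycles $\varphi_W$ is supported on the critical locus, and we normalise it so that $\varphi_0=\kk$.

We fix two further pieces of data. The first is a loop $z$, and $\cM_\delta^\nil(Q)$ denotes the closed substack on which it is nilpotent. The second is a finite set of cycles $\gamma$ which act invertibly on the critical locus, and we put $\Delta=\prod_\gamma\det\gamma$. The \emph{critical CoHA} is
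\begin{equation}\label{eq:coha}
  \cH_{Q,W}=\bigoplus_{\delta\in\N Q_0}\cH_{Q,W,\delta},\qquad
  \cH_{Q,W,\delta}\coloneqq\rH_c\big(\cM_\delta^\nil(Q),\,\varphi_W\otimes\cL_\Delta\big)^\vee\sh{\chi_Q(\delta,\delta)}.
\end{equation}
Representations with nilpotent $z$ form a Serre subcategory, so for $\Delta=1$ this is the algebra of \cite[\S7]{KS11} and \cite{DM20}. The function $\Delta$ is multiplicative in short exact sequences. Hence $\cL_\Delta\boxtimes\cL_\Delta$ and $\cL_\Delta$ have the same pullback to the stack of extensions, and the same construction gives a product on \eqref{eq:coha}. In the language of \cite{KPS24}, tensoring with $\cL_\Delta$ changes the orientation data. The product plays no role in our proofs.

\subsection{Link homology}\label{ssec:HHH}

Fix a braid word $\beta=\sigma_{i_1}^{\pm1}\cdots\sigma_{i_m}^{\pm1}$ on $n$ strands with closure $L$, where we may assume $m\geq1$. Cutting the closed diagram between consecutive crossings gives \emph{segments} $(c,i)$ for $c\in\Z/m$ and $1\leq i\leq n$. The $c$-th crossing lies between the levels $c-1$ and $c$. A colouring $r$ gives each segment a colour $r_{c,i}$, and we write
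\[
  s_c=r_{c-1,i_c}=r_{c,i_c+1},\qquad s'_c=r_{c-1,i_c+1}=r_{c,i_c}
\]
for the two colours at the $c$-th crossing. Writing $\sum_+$ and $\sum_-$ for sums over the positive and negative crossings, we put
\[
  N=\textstyle\sum_i r_{0,i},\qquad D=\sum_i r_{0,i}^2,\qquad \nu=\nu(r)=\sum_- s_c .
\]

Let $V_c=\bigoplus_iV_{c,i}$ with $\dim V_{c,i}=r_{c,i}$. Let $P_c$ be the variety of isomorphisms $g_c\colon V_{c-1}\to V_c$ which are block upper triangular, except that the block
\[
  a_c\colon V_{c-1,i_c}\to V_{c,i_c+1}
\]
may be nonzero. We call this $s_c\times s_c$ matrix the \emph{corner} of $g_c$. The map $a_c\colon P_c\to\Mat_{s_c}$ is smooth, being the restriction of a linear surjection to an open set. The smooth stack
\begin{equation}\label{eq:X}
  \cX\coloneqq\Big[\prod_cP_c\Big/\prod_{c,i}\GL(V_{c,i})\Big]
  \quad\text{has}\quad
  2\dim\cX=m(N^2-D)+2\sum_cs_cs_c' .
\end{equation}
The \emph{tautological classes} are the Chern classes of the bundles $V_{c,i}$.

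Let $\iota\colon\GL_s\hookrightarrow\Mat_s$ be the open inclusion. The sheaf of the diagram is
\[
  \cF\coloneqq\boxtimes_c\,\cF_c,\qquad
  \cF_c=\begin{cases}a_c^*\iota_*\kk&\text{if $c$ is positive},\\ a_c^*\iota_!\kk&\text{if $c$ is negative},\end{cases}
\]
considered on $\cX$ over $\F_p$. The opposite convention would replace $L$ by its mirror image. Since $\iota$ is affine, $\cF$ is a shift of a mixed perverse sheaf. It therefore has a finite weight filtration, whose subquotient $\gr_j\cF$ is a pure complex of weight $j$. The complexes $\cF^{(j)}=(\gr_j\cF)[-j]$ are pure of weight $0$, and the connecting maps form a complex
\begin{equation}\label{eq:chrom}
  \cdots\to\cF^{(j+1)}\to\cF^{(j)}\to\cF^{(j-1)}\to\cdots .
\end{equation}
For any pure complex $\cP$ of weight $0$ we put $\HH_h^w(\cP)\coloneqq\rH^{w-h,w}(\cP)$.

\begin{defn}\label{def:HHH}
The \emph{coloured HOMFLY-PT homology} is the homology of the complex obtained by applying $\HH$ to \eqref{eq:chrom}:
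\[
  \HHH^w_{h,j}(\beta,r)\coloneqq\rH_j\big(\HH^w_h(\cF^{(\bullet)})\big).
\]
\end{defn}

\begin{thm}[{\cite[\S1]{WW17}}]
Up to an overall shift of the gradings, $\HHH(\beta,r)$ is an invariant of the coloured link. It agrees with the homology defined in \cite{MSV11} through the Hochschild homology of singular Soergel bimodules, and its Euler characteristic is the coloured HOMFLY-PT polynomial. If all colours are $1$, it is the homology of \cite{KR08}.
\end{thm}

Indeed, Definition~\ref{def:HHH} is the second page of their spectral sequence. They work with the block diagonal part of $\prod_cP_c$, in which the blocks $i_c$ and $i_c+1$ are merged. Our variety is an equivariant vector bundle over theirs, which changes none of the cohomology groups.

\subsection{Generating series}

We record the two kinds of graded dimensions in the series
\[
  \bbA_{Q,W}(x,q,t)=\sum_{\delta,d,w}\dim\cH^{d,w}_{Q,W,\delta}\;q^{w/2}t^{w-d}x^\delta,\qquad
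  \mathsf P_r(a,q,t)=\sum_{w,h,j}\dim\HHH^w_{h,j}(\beta,r)\;a^hq^{w/2}t^j .
\]
Without potential, nilpotency or twist the CoHA is pure, and the first series is \eqref{eq:DT} up to the sign of $q^{1/2}$. Up to a monomial, the second is the unreduced coloured superpolynomial.

\section{The quiver of a braid}\label{sec:quiver}

In this section we construct $(Q_\beta,W_\beta)$ and reduce its CoHA to Borel--Moore homology. The construction depends only on the braid word.

\subsection{The algebra}

We compose paths like linear maps.

\begin{defn}\label{def:algebra}
The quiver $Q'_\beta$ has as vertices the segments $(c,i)$ and two further vertices $\star,\square$. Its arrows are:
\begin{itemize}
\item for each crossing $c$, an arrow $b_c\colon(c-1,i_c)\to(c,i_c+1)$ and an opposite arrow $\bar b_c$, with a second such pair $b'_c,\bar b'_c$ if $c$ is negative;
\item arrows $g_c^{i'i}\colon(c-1,i)\to(c,i')$ for $i'\leq i$;
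\item arrows $\bar g_c^{\,i'i}\colon(c,i)\to(c-1,i')$ for $i'\leq i$ and for $(i',i)=(i_c+1,i_c)$;
\item arrows $f^{iv}\colon v\to(0,i)$ and $\bar f^{vi}\colon(0,i)\to v$ for $v\in\{\star,\square\}$ and all $i$;
\item a loop $z\colon\star\to\star$ and an arrow $y\colon\square\to\star$.
\end{itemize}
We collect these into matrices $g_c,\bar g_c,f,\bar f$, where the $(i_c+1,i_c)$ entry of $g_c$ is defined to be
\[
  b_c\quad\text{if $c$ is positive},\qquad\qquad b_c+b'_c\quad\text{if $c$ is negative},
\]
and the remaining entries are zero. The algebra $A_\beta$ is the quotient of the path algebra by the entries of the matrices
\begin{equation}\label{eq:relations}
  u\bar u-1,\quad\bar uu-1\quad(u=g_c,\,b_c,\,b'_c,\,f),\qquad\quad
  \bar f\,g_m\cdots g_1\,f-\begin{pmatrix}1+z&y\\0&1\end{pmatrix}.
\end{equation}
\end{defn}

The cycles $\bar b_cb'_c$ are invertible in $A_\beta$, and we put
\[
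  \Delta=\prod_{c\text{ negative}}\det(\bar b_cb'_c).
\]
Let $\cZ_\delta\subset\cM_\delta^\nil(Q'_\beta)$ be the stack of $A_\beta$-modules with nilpotent $z$. It is defined over $\Z$. For a colouring $r$ and $0\leq h\leq N$ we write $k=N-h$ and define
\[
  \delta(r,h)_{(c,i)}=r_{c,i},\qquad\delta(r,h)_\star=k,\qquad\delta(r,h)_\square=h.
\]

\begin{lem}\label{lem:dims}
The stack $\cZ_\delta$ is empty unless $\delta=\delta(r,h)$ for some $r$ and $h$.
\end{lem}
\begin{proof}
After merging the blocks $i_c$ and $i_c+1$, the matrices $g_c$ and $\bar g_c$ are block upper triangular and mutually inverse. Their diagonal blocks are therefore mutually inverse. It follows that $\delta_{(c,i)}=\delta_{(c-1,i)}$ for $i\neq i_c,i_c+1$, and that the merged blocks have equal dimension. Invertibility of $b_c$ gives $\delta_{(c-1,i_c)}=\delta_{(c,i_c+1)}$, so $\delta$ is constant along each component of $L$. Finally, invertibility of $f$ gives $\delta_\star+\delta_\square=N$.
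\end{proof}

\subsection{The potential}

By a \emph{relation} we mean an entry of one of the matrices \eqref{eq:relations}, counting also the entries which happen to be zero. Each relation has a source and a target.

\begin{defn}\label{def:QW}
The quiver $Q_\beta$ is obtained from $Q'_\beta$ in three steps:
\begin{enumerate}
\item for each relation $\varrho$, add an arrow $\lambda_\varrho$ from its target to its source;
\item add an opposite arrow for each arrow present so far, including the loops;
\item add one more loop at $\square$.
\end{enumerate}
The potential is $W_\beta=\sum_\varrho\lambda_\varrho\,\varrho$.
\end{defn}

The quiver $Q_\beta$ is finite and symmetric. All relations hold on the critical locus of $\tr W_\beta$, so there $\tr W_\beta=0$ and $\Delta\neq0$. We write $\cH_\beta$ for the CoHA \eqref{eq:coha} of $(Q_\beta,W_\beta)$ with respect to $z$ and $\Delta$.

For $\delta=\delta(r,h)$, the relations amount to
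\begin{equation}\label{eq:rel}
  \mathrm{rel}(r)=(2m+3)N^2+2\textstyle\sum_+s_c^2+4\sum_-s_c^2
\end{equation}
scalar equations.

\begin{prop}\label{prop:dimred}
We have $\cH_{\beta,\delta}=0$ unless $\delta=\delta(r,h)$, and in that case
\[
  \cH_{\beta,\delta}\cong\HBM(\cZ_\delta,\cL_\Delta)\sh{mD+k^2+2h^2+2\,\mathrm{rel}(r)},
\]
compatibly with weights and tautological classes.
\end{prop}
\begin{proof}
The projection $\pi\colon\cM_\delta(Q_\beta)\to\cM_\delta(Q'_\beta)$ is a vector bundle, say of rank $e$, and $\tr W_\beta$ is linear on its fibres. Let $\cZ'$ be the locus in the base over which this function vanishes identically; it is the stack of all $A_\beta$-modules. The dimensional reduction theorem \cite[Theorem~A.1]{Dav17} states that
\[
  \pi_!\varphi_{W_\beta}\cong\kk_{\cZ'}\sh{-2e},
\]
compatibly with Hodge structures. The function $\Delta$ and the nilpotent locus are both pulled back from the base. We may therefore restrict, tensor with $\cL_\Delta$ and take the dual of compactly supported cohomology, which gives
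\[
  \cH_{\beta,\delta}\cong\HBM(\cZ_\delta,\cL_\Delta)\sh{\chi_{Q_\beta}(\delta,\delta)+2e}.
\]
The vanishing now follows from Lemma~\ref{lem:dims}. For $\delta=\delta(r,h)$, Definition~\ref{def:QW} gives $e=\dim R_\delta(Q'_\beta)+2\,\mathrm{rel}(r)+h^2$. Hence
\[
  \chi_{Q_\beta}(\delta,\delta)+2e=\dim\GL_\delta-\dim R_\delta(Q'_\beta)+e=(mD+k^2+h^2)+2\,\mathrm{rel}(r)+h^2.\qedhere
\]
\end{proof}

\section{Crossings}\label{sec:cross}

In this section and the next we work over $\F_p$. Here we show that the arrows $b_c$ and $b'_c$ reproduce the sheaf $\cF$.

\subsection{Gauss sums}

Fix a nontrivial additive character $\psi$, and let $\Psi(F)$ be the Artin--Schreier sheaf of a function $F$. The Fourier--Deligne transform on $\Mat_s$, taken without a shift, is
\[
  \FT(\cP)=\pr_{1!}\big(\pr_2^*\cP\otimes\Psi(\tr ab)\big),\qquad(a,b)\in\Mat_s\times\Mat_s .
\]
It is an equivalence, it takes additive $!$-convolution to the tensor product, and it is unchanged if $\pr_{1!}$ is replaced by $\pr_{1*}$ \cite[\S\S1.2--1.3]{Lau87}. The next lemma is a sheaf version of Kondo's Gauss sums \cite{Kon63}. Formulas of this type are known for prehomogeneous vector spaces \cite{DG98}, and we include a direct proof.

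\begin{lem}\label{lem:gauss}
Let $\cC$ be one of the local systems $\kk$ and $\cL=\cL_{\det}$ on $\GL_s$. Then
\[
  \FT(\iota_*\cC)\cong\iota_!\cC\otimes\Gamma_\cC,
\]
where $\Gamma_\cC$ is one-dimensional and lies in degree $s^2$. Its weight is $s^2+s$ for $\cC=\kk$, and $s^2$ for $\cC=\cL$. Moreover $\iota_!\cL\cong\iota_*\cL$.
\end{lem}
\begin{proof}
Using $\pr_{1*}$, the transform is the pushforward of $\cC(b)\otimes\Psi(\tr ab)$ along the projection $\Mat_s\times\GL_s\to\Mat_s$. Over the invertible matrices, the substitution $b\mapsto a^{-1}b$ identifies it with $\cC\otimes\Gamma_\cC$, where
\[
  \Gamma_\cC=\rH^\bullet(\GL_s,\cC\otimes\Psi(\tr b)).
\]
We first compute this with compact supports. Let $U$ be the group of upper unitriangular matrices. On a coset $bU$ the trace is an affine-linear function, which is constant only if $b$ is upper triangular. The other cosets contribute nothing, so the answer is
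\[
  \rH_c(U)\otimes\rH_c(\GL_1,\cC\otimes\Psi(b))^{\otimes s}.
\]
Each of the last $s$ factors is a classical Gauss sum: it is a line in degree $1$, of weight $0$ for $\cC=\kk$ and weight $1$ for $\cC=\cL$. Since $\rH_c(U)$ is a line of degree and weight $s^2-s$, Poincar\'e duality gives the stated degree and weight of $\Gamma_\cC$.

It remains to show that the stalks vanish at singular matrices. Up to a twist by a rank one local system on the group, everything is equivariant for left and right multiplication by $\GL_s$. It therefore suffices to treat the origin of the slice
\[
  \Sigma=\left\{\left(\begin{array}{c|c}I_{e\times e}&0\\\hline0&a'\end{array}\right)\ \middle|\ a'\in\Mat_{s-e}\right\},\qquad 0\leq e<s.
\]
The action map $\GL_s\times\GL_s\times\Sigma\to\Mat_s$ is smooth, so by smooth base change the pushforward commutes with restriction to $\Sigma$. The restriction is equivariant for the contracting action $a'\mapsto\lambda^2a'$. By the contraction lemma \cite{Spr84}, its stalk at the origin is its global cohomology
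\[
  \rH^\bullet\big(\Sigma\times\GL_s,\ \cC(b)\otimes\Psi(\tr b_{11}+\tr a'b_{22})\big),
\]
where the $b_{ij}$ are the blocks of $b$. By Poincar\'e duality we may again use compact supports. Integrating over $a'$ leaves the locus $b_{22}=0$, on which $b_{12}$ is injective. The matrices $\left(\begin{smallmatrix}1&0\\\xi&1\end{smallmatrix}\right)$ act freely on this locus from the right. They preserve $\det b$ and change $\tr b_{11}$ by the nonzero linear form $\tr(b_{12}\xi)$. Each orbit thus has vanishing compactly supported cohomology, and the stalk is zero.

The same slice shows that the stalk of $\iota_*\cL$ at a matrix of rank $e<s$ is $\rH^\bullet(\GL_{s-e},\cL)$. This vanishes because $\GL_{s-e}\cong\mathsf{SL}_{s-e}\times\GL_1$ as a variety and $\rH^\bullet(\GL_1,\cL)=0$.
\end{proof}

\subsection{Sums of two isomorphisms}

Let $\add\colon\GL_s\times\GL_s\to\Mat_s$ be the map $(b,b')\mapsto b+b'$. The local system $\cL\boxtimes\cL$ on its source is $\cL_{\det(b^{-1}b')}$.

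\begin{prop}\label{prop:jacobi}
There is an isomorphism, equivariant for left and right multiplication,
\[
  \add_*\big(\omega\otimes\cL_{\det(b^{-1}b')}\big)\cong\iota_!\,\omega_{\GL_s}\sh{s^2-s}[s].
\]
\end{prop}
\begin{proof}
The complex $\add_!(\cL\boxtimes\cL)$ is the convolution square of $\iota_!\cL\cong\iota_*\cL$. By Lemma~\ref{lem:gauss} its Fourier transform is
\[
  (\iota_!\cL\otimes\Gamma_\cL)^{\otimes2}\cong\iota_!\kk\otimes\Gamma_\cL^{\otimes2}\cong\FT(\iota_*\kk)\otimes J,\qquad J=\Gamma_\cL^{\otimes2}\otimes\Gamma_\kk^\vee .
\]
Hence $\add_!(\cL\boxtimes\cL)\cong\iota_*\kk\otimes J$, where $J$ is a line of degree $s^2$ and weight $s^2-s$. The claim is the Verdier dual of this isomorphism. Both sides are shifts of perverse sheaves and the group is connected, so the isomorphism is automatically equivariant.
\end{proof}

\begin{rem}\label{rem:jacobi}
For $s=1$ this lifts a classical Jacobi sum. If $\epsilon$ is the quadratic character of $\F_p^\times$, then $\sum_{b+b'=a}\epsilon(-b'/b)$ equals $-1$ for $a\neq0$, and $p-1$ for $a=0$.
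\end{rem}

Let $\widetilde\cX$ be the stack which classifies a point $(g_c)$ of $\cX$ together with isomorphisms $b_c$ and $b'_c$, such that $a_c=b_c$ at positive crossings and $a_c=b_c+b'_c$ at negative crossings. It carries the function $\Delta$ and a forgetful map $\forg\colon\widetilde\cX\to\cX$.

\begin{cor}\label{cor:crossings}
There is an isomorphism
\[
  \forg_*(\omega_{\widetilde\cX}\otimes\cL_\Delta)\cong\cF\sh{2\dim\cX+\textstyle\sum_-s_c^2-\nu}[\nu].
\]
\end{cor}
\begin{proof}
Before taking quotients, $\forg$ is a product over the crossings. Each factor is the base change of $\iota$ or $\add$ along the smooth map $a_c$. Now apply smooth base change, the K\"unneth formula and Proposition~\ref{prop:jacobi}, and use $\omega_\cX=\kk\sh{2\dim\cX}$.
\end{proof}

\section{Closure}\label{sec:closure}

In this section we show that the condition \eqref{eq:closureintro} computes $\HH_h$. Let $V=V_0$ and $G=\GL(V)=\GL_N$, with its standard Borel subgroup $B$ and torus $T$. We write $\adq GH$ for the quotient of $G$ by the conjugation action of a subgroup $H$. The monodromy around the braid is the map
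\[
  \mon\colon\cX\to\adq GG,\qquad(g_c)\mapsto g_m\cdots g_1 .
\]

\subsection{Character sheaves}

The \emph{Grothendieck--Springer sheaf} $\cE$ is the pushforward of $\kk$ along the proper map $\adq BB\to\adq GG$. This map is small, and it is an $S_N$-cover over the regular semisimple locus. The deck transformations therefore extend to an action of $S_N$ on $\cE$, and $\cE$ decomposes into geometrically simple summands $\cE_\lambda$. Let $\mu$ be a composition of $N$, with parabolic subgroup $\Pi_\mu$ and Young subgroup $S_\mu$. Smallness likewise identifies the invariants $\cE^{S_\mu}$ with the pushforward of $\kk$ from $\adq{\Pi_\mu}{\Pi_\mu}$ \cite{BM83}.

\begin{defn}
A complex on $\adq GG$ is \emph{unipotent} if it is pure of weight $0$ and, over $\overline\F_p$, is a finite direct sum of shifts of the $\cE_\lambda$.
\end{defn}

We use the following theorem of Lusztig \cite[\S18]{Lus85}, which is special to type A; see also \cite[\S3]{HL23}. For any $\tau\in S_N$, the pushforward of the intersection complex of $\overline{B\tau B}$ along $\adq GB\to\adq GG$ is geometrically a sum of shifts of the $\cE_\lambda$.

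\begin{lem}\label{lem:unipotent}
The complexes $\mon_*\cF^{(j)}$ are unipotent.
\end{lem}
\begin{proof}
Let $\Pi_c\subset\GL(V_c)$ be the group of block upper triangular matrices. The sheaf $\cF_c$ is equivariant for $\Pi_c\times\Pi_{c-1}$, so the $\cF^{(j)}$ are equivariant for the product of these groups. We factor $\mon$ as
\[
  \cX\longrightarrow\Big[\prod_cP_c\Big/\prod_c\Pi_c\Big]\longrightarrow\adq G{\Pi_0}\longrightarrow\adq GG .
\]
The first map is a fibration in affine spaces, along which $\cF^{(j)}$ descends. The other two maps are proper, so $\mon_*\cF^{(j)}$ is pure of weight $0$.

The second map is a quotient of the multiplication map $P_m\times^{\Pi_{m-1}}\cdots\times^{\Pi_1}P_1\to G$, which is $\Pi_0\times\Pi_0$-equivariant. By the decomposition theorem, the pushforward to $\adq G{\Pi_0}$ is geometrically a sum of shifts of intersection complexes of varieties $\overline{B\tau B}$. Any complex on $\adq G{\Pi_0}$ is a summand of the pushforward of its pullback along the flag bundle $\adq GB\to\adq G{\Pi_0}$. The claim now follows from Lusztig's theorem.
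\end{proof}

For unipotent complexes $\cP$ and $\cP'$, the group $\Ext^d(\cP,\cP')$ has weights $\geq d$. We call the elements of
\[
  \Pure(\cP,\cP')\coloneqq\bigoplus_d\Ext^{d,d}(\cP,\cP')
\]
\emph{pure morphisms}. They are closed under composition. They raise degree and weight by the same amount, so they act on each $\HH_h$.

\begin{lem}\label{lem:pureiso}
Every unipotent complex is isomorphic, through pure morphisms of degree $0$, to a direct sum of complexes $\cE_\lambda\sh a$.
\end{lem}
\begin{proof}
Choose a geometric isomorphism $\phi$ with such a sum, and let $\phi'$ be its inverse. Both have components of weight $\geq0$ only, and weights add under composition. Their components of weight $0$ are therefore mutually inverse.
\end{proof}

Put $\sA=\Pure(\cE,\cE)$ and $\sR=\rH^\bullet(BT)$. The ring $\sR$ acts on $\cE$ by cup product, so $\sR$ and $S_N$ both map to $\sA$. The first claim of the next lemma is the analogue for $\GL_N$ of \cite[Theorem~1]{Tri21}.

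\begin{lem}\label{lem:A}
We have $\sA=\sR\rtimes S_N$. As an $\sA$-module, $\HH_h(\cE)\cong\sR\otimes\Lambda^h(\kk^N)$, where $\kk^N$ is the permutation representation and the generators have weight $2h$.
\end{lem}
\begin{proof}
We have
\[
  \rH^\bullet(\cE)=\rH^\bullet(\adq BB)=\rH^\bullet(BT\times T)=\sR\otimes\Lambda^\bullet(\kk^N),
\]
where $\kk^N=\rH^1(T)$ has degree $1$ and weight $2$. Restriction to the regular semisimple locus is injective on this group, so $S_N$ acts by permuting the coordinates in both factors. This gives the description of $\HH_h(\cE)$.

The stack $\adq BB$ is smooth of dimension $0$, so $\Ext^\bullet(\cE,\cE)$ is the Borel--Moore homology of its fibre product with itself over $\adq GG$. The Bruhat decomposition cuts this fibre product into $N!$ strata $\adq{B_\tau}{B_\tau}$, where $B_\tau=B\cap\tau B\tau^{-1}$. Each stratum is smooth of dimension $0$ with cohomology $\sR\otimes\Lambda^\bullet(\kk^N)$. Hence $\dim\sA^d\leq N!\dim\sR^d$ for all $d$.

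The action on $\HH_0(\cE)=\sR$ gives maps
\[
  \sR\otimes\kk[S_N]\longrightarrow\sA\longrightarrow\End_\kk(\sR).
\]
Their composite is the standard faithful representation of $\sR\rtimes S_N$. The first map is therefore injective, and it is bijective by the dimension bound. The second map is then an algebra isomorphism onto $\sR\rtimes S_N$.
\end{proof}

\subsection{The closure functor}

For $0\leq h\leq N$ and $k=N-h$, consider the variety
\[
  Y_h\coloneqq\big\{(g,S)\ \big|\ g\in G\text{ unipotent},\ S\subset V\text{ of dimension }k,\ \im(g-1)\subset S\big\}.
\]
Let $\pi\colon[Y_h/G]\to\adq GG$ be the projection, and define
\[
  \Theta_h(\cP)\coloneqq\rH^\bullet([Y_h/G],\pi^!\cP),\qquad\theta\coloneqq h^2-3h+2N .
\]

\begin{lem}\label{lem:Theta}
The group $\Theta_h^d(\cE)$ is pure of weight $d$. As an $\sA$-module, $\Theta_h(\cE)\cong\sR\otimes\Lambda^h(\kk^N)$, with generators in degree $\theta+2h$.
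\end{lem}
\begin{proof}
Let $\mu=(\mu_1,\dots,\mu_u)$ be a composition of $N$ with positive parts, and let $\Pi=\Pi_\mu$. Since $\adq\Pi\Pi$ is smooth of dimension $0$, base change gives
\[
  \Theta_h(\cE)^{S_\mu}=\Theta_h(\cE^{S_\mu})=\HBM(\cY_\mu),\qquad\cY_\mu=\big[\{(g,S)\in Y_h\mid g\in\Pi\}/\Pi\big].
\]
We stratify $\cY_\mu$ by the $\Pi$-orbit of $S$. The orbits are indexed by the dimensions $(h_1,\dots,h_u)$ of the graded pieces of the flag induced on $V/S$, where $0\leq h_i\leq\mu_i$ and $\sum_ih_i=h$.

Fix $S$ in such an orbit, with stabiliser $\Pi_S$. Split the flag as $V=\bigoplus_i(S_i\oplus S'_i)$, with $S=\bigoplus_iS_i$ and $\dim S'_i=h_i$. The Lie algebra of $\Pi_S$ consists of the blocks
\[
  S_{i'}\to S_i,\qquad S'_{i'}\to S_i,\qquad S'_{i'}\to S'_i\qquad(i\leq i').
\]
The stratum is $[\Xi/\Pi_S]$, where $\Xi$ is the set of possible matrices $g-1$. Inside the Lie algebra, $\Xi$ is cut out by two conditions: the blocks $S'_{i'}\to S'_i$ vanish, and the blocks $S_i\to S_i$ are nilpotent. Thus $\Xi$ is a product of nilpotent cones and a vector space. In particular it is irreducible, and
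\[
  -2\dim[\Xi/\Pi_S]=2k+h^2+\textstyle\sum_ih_i^2\ \geq\ 2k+h^2+h=\theta+2h .
\]
Equality holds exactly when every $h_i$ is $0$ or $1$, which happens for $\binom uh$ strata. Counting components of top dimension gives
\begin{equation}\label{eq:invariants}
  \dim E^{S_\mu}=\binom uh,\qquad\text{where }E\coloneqq\Theta_h^{\theta+2h}(\cE).
\end{equation}

Now take $\Pi=B$. Then equality holds for every stratum, each $\Xi$ is a vector space, and each $\Pi_S$ is an extension of $T$ by a unipotent group. The homology of a stratum is therefore a free $\sR$-module on one generator, of degree and weight $\theta+2h$. All degrees are even, so the long exact sequences of the stratification break into short exact sequences. Hence $\Theta_h(\cE)$ is pure, and $\sR\otimes E\to\Theta_h(\cE)$ is an isomorphism of $\sA$-modules.

It remains to identify the representation $E$. The $S_a$-invariants of $\Lambda^\bullet(\kk^a)$ are one-dimensional in degrees $0$ and $1$, and vanish in higher degrees. The $S_\mu$-invariants of $\Lambda^h(\kk^N)$ therefore have dimension $\binom uh$. The permutation characters of the Young subgroups span the class functions on $S_N$, so \eqref{eq:invariants} forces $E\cong\Lambda^h(\kk^N)$.
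\end{proof}

\begin{prop}\label{prop:natural}
For every unipotent complex $\cP$ the group $\Theta_h^d(\cP)$ is pure of weight $d$, and there is an isomorphism
\[
  \Theta_h^{w+\theta}(\cP)\cong\HH_h^w(\cP)
\]
which is natural with respect to pure morphisms.
\end{prop}
\begin{proof}
Let $\Phi$ be either $\Theta_h$ or $\HH_h$. The evaluation map
\[
  \Pure(\cE,\cP)\otimes_\sA\Phi(\cE)\longrightarrow\Phi(\cP)
\]
respects degrees and weights, and is natural for pure morphisms. It is bijective for $\cP=\cE$. It is then bijective for direct sums of the $\cE_\lambda\sh a$, and by Lemma~\ref{lem:pureiso} for all unipotent $\cP$. By Lemmas~\ref{lem:A} and~\ref{lem:Theta}, the $\sA$-modules $\Theta_h(\cE)$ and $\HH_h(\cE)$ are isomorphic up to a shift by $\theta$, and the first one is pure. Tensoring a fixed isomorphism with $\Pure(\cE,\cP)$ gives the result.
\end{proof}

The proof also shows that $\HH_h(\cP)=0$ unless $0\leq h\leq N$. The advantage of $\Theta_h$ over $\HH_h$ is that it is a cohomological functor, so we can apply it to the mixed sheaf $\mon_*\cF$ itself.

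\begin{cor}\label{cor:closure}
There is an isomorphism, linear over the tautological classes,
\[
  \Theta_h^{d,w}(\mon_*\cF)\cong\HHH^{\,w-\theta}_{h,\,w-d}(\beta,r).
\]
\end{cor}
\begin{proof}
The weight filtration of $\cF$ gives a Frobenius-equivariant spectral sequence converging to $\Theta_h(\mon_*\cF)$. On its first page, the term of total degree $d$ and filtration index $j$ is
\[
  \Theta_h^d(\mon_*\gr_j\cF)=\Theta_h^{d+j}(\mon_*\cF^{(j)}).
\]
By Lemma~\ref{lem:unipotent} and Proposition~\ref{prop:natural}, this term is pure of weight $d+j$. The differential on the $e$-th page maps $(d,j)$ to $(d+1,j-e)$ and preserves weights, so it vanishes for $e\geq2$. For fixed $(d,w)$ only the index $j=w-d$ contributes. Hence there is no extension problem, and
\[
  \Theta_h^{d,w}(\mon_*\cF)=\rH_{w-d}\big(\Theta_h^w(\mon_*\cF^{(\bullet)})\big).
\]
The maps in \eqref{eq:chrom} are defined over $\F_p$, so they induce pure morphisms between the complexes $\mon_*\cF^{(j)}$. Cup products with tautological classes are pure morphisms as well. Proposition~\ref{prop:natural} therefore identifies the complex on the right, together with its tautological action, with
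\[
  \HH_h^{w-\theta}(\mon_*\cF^{(\bullet)})=\HH_h^{w-\theta}(\cF^{(\bullet)}).\qedhere
\]
\end{proof}

\section{The correspondence}

\subsection{Borel--Moore homology}

We now combine the descriptions of the crossings and of the closure.

\begin{lem}\label{lem:fibre}
Up to nilpotents in the structure sheaf, $\cZ_{\delta(r,h)}$ is an affine bundle of rank $kh$ over the fibre product of $\widetilde\cX$ and $[Y_h/G]$ over $\adq GG$.
\end{lem}
\begin{proof}
In an $A_\beta$-module the barred arrows are determined by the others, and the inverse of an element of $P_c$ has the shape prescribed for $\bar g_c$. The arrows $g_c,b_c,b'_c$ thus amount to a point of $\widetilde\cX$, whose monodromy we call $g$. Modulo $\GL_k\times\GL_h$, the isomorphism $f$ is a decomposition $V=S\oplus S'$ with $\dim S=k$. The last matrix in \eqref{eq:relations} determines $y$ and $z$, and imposes $\im(g-1)\subset S$. Given this inclusion, $z$ is nilpotent if and only if $g$ is unipotent. Finally, the complements $S'$ of a fixed $S$ form a torsor under $\operatorname{Hom}(V/S,S)$.
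\end{proof}

\begin{thm}\label{thm:BM}
For every braid $\beta$, colouring $r$ and $0\leq h\leq N$, the complex stack $\cZ_{\delta(r,h)}$ satisfies
\[
  \HBM^{d,w}(\cZ_{\delta(r,h)},\cL_\Delta)\cong\HHH^{\,w+\eta}_{h,\;w-d-\nu}(\beta,r),\qquad
  \eta=2kh+2\dim\cX+\textstyle\sum_-s_c^2-\nu-\theta .
\]
The isomorphism is linear over the tautological classes.
\end{thm}
\begin{proof}
By Lemma~\ref{lem:compare} we may work over $\F_p$ for a large prime $p$. Lemma~\ref{lem:fibre}, base change and Corollary~\ref{cor:crossings} give
\begin{align*}
  \HBM(\cZ_{\delta(r,h)},\cL_\Delta)
  &\cong\Theta_h\big(\mon_*\forg_*(\omega_{\widetilde\cX}\otimes\cL_\Delta)\big)\sh{2kh}\\
  &\cong\Theta_h(\mon_*\cF)\sh{\eta+\theta}[\nu].
\end{align*}
The result follows from Corollary~\ref{cor:closure} and \eqref{eq:shift}.
\end{proof}

\begin{rem}
The role of the twist can be seen by counting points for the uncoloured Hopf link. For $\beta=\sigma_1^{-2}$ and $h=2$ the monodromy is trivial, and we sum over pairs of lines in a plane. The corners vanish exactly when the lines coincide. Fixing the first line and using Remark~\ref{rem:jacobi}, we find the twisted count $p+(p-1)^2$. For the mirror image $\beta=\sigma_1^2$ and $h=0$ we again fix a line, and count unipotent matrices $g$ together with a second line distinct from the first and from its translate by $g$. This gives $p^2+(p^2-p)(p-1)=p\big(p+(p-1)^2\big)$. The two counts agree up to a power of $p$, as expected from the behaviour of the HOMFLY-PT polynomial under mirror images.
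\end{rem}

\subsection{The CoHA}

The shift $\eta$ is quadratic in $h$. The arrows added in Definition~\ref{def:QW} were chosen so that the normalisation of the CoHA cancels this dependence. Put
\[
  \kappa(r)\coloneqq(5m+7)N^2+2\textstyle\sum_cs_cs'_c+4\sum_+s_c^2+9\sum_-s_c^2-2N-\nu .
\]

\begin{thm}\label{thm:main}
Let $\beta$ be any braid. Then $\cH_{\beta,\delta}=0$ unless $\delta=\delta(r,h)$, and
\[
  \cH^{d,w}_{\beta,\delta(r,h)}\cong\HHH^{\,w+3h+\kappa(r)}_{h,\;w-d-\nu(r)}(\beta,r),
\]
linearly over the tautological classes. In particular $\gr^W\cH_\beta\cong\bigoplus_r\HHH(\beta,r)$ up to regrading.
\end{thm}
\begin{proof}
By Proposition~\ref{prop:dimred} and Theorem~\ref{thm:BM}, it only remains to add the two shifts. Using \eqref{eq:X} and $k+h=N$, we find
\begin{align*}
  &\eta+mD+k^2+2h^2+2\,\mathrm{rel}(r)\\
  &\qquad=(k^2+2kh+h^2)+3h-2N+mN^2+2\textstyle\sum_cs_cs'_c+\sum_-s_c^2-\nu+2\,\mathrm{rel}(r).
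\end{align*}
By \eqref{eq:rel}, this equals $3h+\kappa(r)$.
\end{proof}

Suppose finally that $L$ is a knot, and that $\beta$ has $m_+$ positive and $m_-$ negative crossings. A colouring is then a single integer $r$, and
\[
  \nu(r)=m_-r,\qquad\kappa(r)=Fr^2-(2n+m_-)r,\qquad F\coloneqq(5m+7)n^2+6m_++11m_- .
\]

\begin{cor}\label{cor:series}
For every knot there is an identity
\[
  \sum_{r\geq0}q^{-Fr^2/2}\,\mathsf P_r(a,q,t)\,x^r=\bbA_{Q_\beta,W_\beta}\big((x_v),q,t\big),
\]
where $x_\square=aq^{3/2}$, $\,x_{(0,1)}=x\,q^{-n-m_-/2}\,t^{-m_-}$, and $x_v=1$ at all other vertices.
\end{cor}
\begin{proof}
For each $r$, only the dimension vectors $\delta(r,h)$ with $0\leq h\leq nr$ contribute, so the specialisation is well defined. By Theorem~\ref{thm:main}, a class in $\cH^{d,w}_{\beta,\delta(r,h)}$ contributes the monomial $a^hq^{(w+3h-(2n+m_-)r)/2}t^{w-d-m_-r}x^r$ to both sides.
\end{proof}

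The factor $q^{-Fr^2/2}$ is the usual framing factor of the knots-quivers correspondence. Adding a loop at $(0,1)$ which does not occur in the potential increases $F$ by one, so every larger value of $F$ is realised as well.

\end{document}
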